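\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{Bounded independence fools convex sets, with the optimal rate\\
and nearly optimal dependence on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a sum of $k$-wise independent $d$-dimensional random vectors, and the sum of
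fully independent vectors with the same marginal laws, differ on every convex set by at most
a constant times $k^{-1/2}\min\{d,\,d^{3/4}\log(2d)(\log k)^{3/2}\}$. The marginal laws and
the number of summands are arbitrary. The rate $k^{-1/2}$ is optimal in every fixed
dimension. The bound is small once $k$ exceeds $d^{3/2}$ by a polylogarithmic factor, and we
show that the difference can be $1/2$ when $k$ is a small multiple of $d^{3/2}$. As an
application, we obtain sandwiching polynomials for convex sets on the discrete cube.
\end{abstract}

\section{Introduction}

Let $\xi_1,\dots,\xi_n$ be independent uniform signs. Let $\xi_1',\dots,\xi_n'$ be uniform
signs that are only $k$-wise independent, meaning that any $k$ of them are independent.
Diakonikolas, Gopalan, Jaiswal, Servedio and Viola \cite{DGJSV} showed that, for $k\ge2$ and
all real weights $a_i$,
\begin{equation}\label{one}
\sup_{t\in\R}\Big|\P\Big(\sum_i a_i\xi_i\le t\Big)-\P\Big(\sum_i a_i\xi_i'\le t\Big)\Big|
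\le Ck^{-1/2}\log k .
\end{equation}
One says that bounded independence fools halfspaces. The bound involves neither $n$ nor the
weights, so it also covers sums that are far from Gaussian.

Our goal is a $d$-dimensional form of \eqref{one}, uniform over all convex sets, for summands
with arbitrary distributions. We determine the optimal rate in $k$ for every $d$. We also
determine, up to logarithmic factors, how much independence is needed as $d$ grows: the
answer is $d^{3/2}$.

The case of equal weights in \eqref{one} goes back to Benjamini, Gurel-Gurevich and Peled
\cite{BGP}. In higher dimensions, most results concern sets with a short description. For an
intersection of $m$ halfspaces and error $\varepsilon$, Diakonikolas, Kane and Nelson
\cite{DKN} showed that $k=O(m^4/\varepsilon^2)$ suffices for Gaussian inputs. Gopalan,
O'Donnell, Wu and Zuckerman \cite{GOWZ} obtained $k=\widetilde O(m^6/\varepsilon^2)$ for
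discrete product laws, with an extra factor polynomial in the reciprocal of the smallest
atom. Recently, Diakonikolas and Kane \cite{DK} obtained
$k=\widetilde O(q^2/\varepsilon^2)$ for threshold functions of degree $q$ of Gaussian inputs.
General convex sets were treated by Klivans, Stavropoulos and Vasilyan \cite{KSV}. For convex
sets depending on $d$ linear forms of Gaussian inputs, they constructed sandwiching
polynomials of degree $\widetilde O(d^5)$ at constant error, so that $k=\widetilde O(d^5)$
suffices in that case. Their method requires light tails, and it requires the
$r$-neighbourhood of the boundary to have probability $O(r)$. The second condition fails for
discrete inputs. To our knowledge, no bound independent of $n$ was known for general convex
sets even in the case of random signs.

We first choose coordinates in which few summands are large. The large summands are handled
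by inclusion--exclusion, and the others by Fourier inversion after a little noise is added.
The separation into large and small summands is in the spirit of the critical index of
Servedio \cite{Se}, and Fourier smoothing was used for bounded independence in \cite{DKN}.
The main work is to remove the noise. For the bound without logarithms we do so by a
recursive inequality, of the kind used in multivariate normal approximation by Rinott and
Rotar \cite{RR}, Fang and R\"ollin \cite{FR} and Fang \cite{Fa}. For the bound with
$d^{3/4}$ we prove a Littlewood--Offord inequality for convex boundaries, which reduces the
problem to a nearly Gaussian one.

Section 2 contains the main theorem. Section 3 applies it on the discrete cube and gives the
lower bounds, and Section 4 contains the proof. The letters $C$ and $c$ stand for positive
absolute constants whose values may change. We write $|\cdot|$ for the Euclidean norm, $I$
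for the identity matrix, $\preceq$ for the positive semidefinite order, and $Z$ for a
standard Gaussian vector in $\R^d$ independent of everything else.

\section{Main results}

For random vectors $U$ and $V$ in $\R^d$, put
\[
d_c(U,V)=\sup_A|\P(U\in A)-\P(V\in A)|,
\]
where $A$ ranges over the convex Borel sets. The supremum over all Borel sets is denoted by
$\dtv(U,V)$.

\begin{theorem}\label{main}
Let $k\ge2$. Let $X_1,\dots,X_n$ be independent random vectors in $\R^d$, and let
$Y_1,\dots,Y_n$ be $k$-wise independent, with $Y_i$ distributed as $X_i$ for each $i$. Put
$S=\sum_iX_i$ and $T=\sum_iY_i$. Then
\begin{equation}\label{first}
d_c(S,T)\le \frac{Cd}{\sqrt k}
\end{equation}
and
\begin{equation}\label{second}
d_c(S,T)\le \frac{Cd^{3/4}\log(2d)(\log k)^{3/2}}{\sqrt k}.
\end{equation}
\end{theorem}

\begin{remark}
No moment, boundedness or non-degeneracy condition is imposed. Any normal approximation for
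$S$ can be transferred to $T$. For example, if the $X_i$ are centred and $\Cov(S)=I$, then
Ling \cite{Li} proved that $d_c(S,Z)\le C\sum_i\E|X_i|^3$. The same bound therefore holds
for $T$, with the right-hand side of \eqref{first} or \eqref{second} added.
\end{remark}

\begin{remark}
By Proposition \ref{cube}(ii), the rate $k^{-1/2}$ in \eqref{first} cannot be improved for
any $d$. By \eqref{second}, $d_c(S,T)\to0$ whenever $k/(d^{3/2}\log^5(2d))\to\infty$, and by
Proposition \ref{cube}(iii) the power $d^{3/2}$ cannot be lowered. We do not know which
logarithmic factors are necessary. Nor do we claim that the product $d^{3/4}k^{-1/2}$ is
sharp for all intermediate pairs $(d,k)$.
\end{remark}

\section{An application}

Consider a function on $\{-1,1\}^n$ of the form
\begin{equation}\label{concept}
f(x)=\one\{Mx\in A\},
\end{equation}
where $M$ is any real $d\times n$ matrix and $A\subset\R^d$ is convex. Polynomials $p_-$ and
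$p_+$ are said to \emph{$\varepsilon$-sandwich} $f$ if $p_-\le f\le p_+$ on the cube and
$\E(p_+-p_-)(\xi)\le\varepsilon$, where $\xi$ is uniform on the cube. If they have degree at
most $k$, then $|\E f(\xi)-\E f(\xi')|\le\varepsilon$ for every vector $\xi'$ of $k$-wise
independent uniform signs. Conversely, if this last inequality holds for all such $\xi'$,
then $f$ is $2\varepsilon$-sandwiched by polynomials of degree at most $k$. This is the
duality theorem of Bazzi \cite{Baz}.

\begin{proposition}\label{cube}
\textup{(i)} For $0<\varepsilon<1$, every function \eqref{concept} is
$\varepsilon$-sandwiched by polynomials of degree at most
\[
C\varepsilon^{-2}\min\{d^2,\ d^{3/2}\log^5(3d/\varepsilon)\}.
\]
\textup{(ii)} For all $d$ and $k$, there are a function \eqref{concept} and $k$-wise
independent uniform signs $\xi'$ with $|\E f(\xi)-\E f(\xi')|\ge c/\sqrt k$.

\noindent\textup{(iii)} If $d$ is large and $k\le d^{3/2}/250$, they can be chosen so that
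$|\E f(\xi)-\E f(\xi')|\ge1/2$.
\end{proposition}

\begin{remark}
An intersection of $m$ halfspaces has the form \eqref{concept} with $d\le m$. Thus (i)
replaces $m^6$ in \cite{GOWZ} by $m^{3/2}$, up to logarithms, and it allows any number of
facets when $d$ is given. The exponent $3/2$ may also be compared with the exponent $5$ in
\cite{KSV}. That paper concerns Gaussian inputs, and its conclusion needs only matching
moments, which is a weaker hypothesis than $k$-wise independence.
\end{remark}

\begin{proof}[Proof of Proposition \ref{cube}]
For (i), apply Theorem \ref{main} with $X_i$ equal to $\xi_i$ times the $i$th column of $M$,
and use the duality theorem.

Part (ii) is the standard parity example, and it is enough to take $d=1$. Let $n=k+1$, and
let $\xi'$ be uniform on the points with an even number of minus signs. Let $j$ be an odd
integer nearest to $n/2$, and put $f(x)=\one\{\sum_ix_i=n-2j\}$. Then $\E f(\xi')=0$ and
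$\E f(\xi)=2^{-n}\binom nj\ge c/\sqrt k$.

For (iii), put $N=\lfloor\sqrt d/21\rfloor$ and arrange $n=dN$ signs in $d$ rows of length
$N$. Let $Mx$ be the vector of row sums. Let $\pi(x)\in\mathbb F_2^d$ record the parity of
the number of minus signs in each row. The binary entropy of $1/10$ is less than $0.47$.
Hence, by the Gilbert--Varshamov bound, there is a linear code
$\mathcal C\subset\mathbb F_2^d$ with at most $2^{d/2}$ words whose dual has minimum
distance greater than $d/10$. Let $\xi'$ be uniform on $\{x:\pi(x)\in\mathcal C\}$. This set
is a linear code whose nonzero dual words have weight greater than $Nd/10$. So $\xi'$
consists of $\lfloor Nd/10\rfloor$-wise independent uniform signs, which is enough for large
$d$.

Put $S=M\xi$ and $T=M\xi'$, and let $\Lambda$ be the support of $T$. Both $|S|^2$ and $|T|^2$
have mean $Nd$ and variance at most $2dN^2$. Each is therefore within $4N\sqrt d$ of $Nd$
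with probability at least $7/8$. Let $A$ be the convex hull of
$\{z\in\Lambda:|z|^2\le Nd+4N\sqrt d\}$. Then $\P(T\in A)\ge7/8$.

The vector $\pi(\xi)$ is uniform. With probability at least $1-2^{-0.03d}$, its Hamming
distance from $\mathcal C$ exceeds $d/10$, and then $|S-z|^2>0.4d$ for all $z\in\Lambda$.
Suppose that in addition $S\in A$, and write $S$ as a convex combination $\sum_zw_zz$ of the
points defining $A$. Then
\[
Nd+4N\sqrt d\ge\sum_zw_z|z|^2=|S|^2+\sum_zw_z|z-S|^2>|S|^2+0.4d .
\]
Since $8N\sqrt d<0.4d$, this forces $|S|^2<Nd-4N\sqrt d$. Hence
$\P(S\in A)\le1/8+2^{-0.03d}\le3/8$.
\end{proof}

\section{Proof of main theorem}

Let $(X_i')$ be an independent copy of $(X_i)$. For a parameter $\delta>0$, define
\[
D_i=X_i-X_i',\qquad b_i=D_i\min\{1,\delta/|D_i|\},
\]
with $b_i=0$ when $D_i=0$. For a Lipschitz function $f$ on $\R^d$, put $f_u(x)=\E f(x+uZ)$.
If $f$ is convex, then $u\mapsto f_u(x)$ is convex and even. It is therefore nondecreasing
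on $[0,\infty)$, and
\begin{equation}\label{conv}
0\le f_u-f\le f_{2u}-f_u .
\end{equation}

By inner regularity, and because the convex hull of a compact set is compact, the supremum
defining $d_c$ may be restricted to nonempty compact convex sets. For such a set $A$, let
\[
g(x)=\max_{|e|=1}\min_{a\in A}\ip{e,x-a}
\]
be the signed distance. It is convex and $1$-Lipschitz, and it has a subgradient of length
one at every point. Moreover $A=\{g\le0\}$ and $|g|=\dist(\cdot,\partial A)$.

We quote four known results.

\begin{lemma}[Ball \cite{Ba}, Bentkus \cite{Be}]\label{ball}
The points of a convex set that lie within distance $r$ of its complement have standard
Gaussian measure at most $Cd^{1/4}r$.
\end{lemma}

Applied to $\{g\le t+r\}$, this gives $\P(t<g(Z)\le t+r)\le Cd^{1/4}r$ for every real $t$.

\begin{lemma}[Fang and R\"ollin \cite{FR}; see also \cite{Fa}]\label{hermite}
Let $\varphi$ be the density of $Z$, and let $\|\cdot\|$ be the Hilbert--Schmidt norm. For
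every tensor $a$ of order $m$,
$\E\big(\ip{a,\nabla^m\varphi(Z)}/\varphi(Z)\big)^2\le m!\,\|a\|^2$.
\end{lemma}

Let $\psi$ be $1$-Lipschitz. Gaussian integration by parts, the Cauchy--Schwarz inequality
and Lemma \ref{hermite} give
$\|\nabla^m\partial_r\psi_u(x)\|^2\le m!\,u^{-2m}\,\E(\partial_r\psi(x+uZ))^2$. Summing over
$r$ yields
\begin{equation}\label{hs}
\|\nabla^2\psi_u\|\le u^{-1},\qquad \|\nabla^3\psi_u\|\le\sqrt2\,u^{-2}.
\end{equation}

\begin{lemma}[Matrix Bernstein inequality, Tropp \cite{Tr}]\label{bern}
Let $v_i$ be independent vectors in $\R^d$ with $|v_i|\le\delta$ and
$\sum_i\E v_iv_i^t\preceq I$. Then $\sum_i(v_iv_i^t-\E v_iv_i^t)$ has operator norm at most
$1/8$ with probability at least $1-2de^{-c/\delta^2}$.
\end{lemma}

\begin{lemma}[Geometric Brascamp--Lieb inequality, see Barthe \cite{Bar}]\label{bl}
Let $\omega$ be a centred Gaussian vector whose covariance is a multiple of the identity.
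Let $P_i$ be orthogonal projections, and let $p_i>0$ satisfy $\sum_ip_iP_i\preceq I$. Then,
for nonnegative functions $f_i$,
$\E\prod_if_i(P_i\omega)^{p_i}\le\prod_i(\E f_i(P_i\omega))^{p_i}$.
\end{lemma}

This is usually stated with $\sum_ip_iP_i=I$. The form above follows by adding projections
for which $f_i=1$.

It is enough to prove the theorem under the following assumption.

\medskip\noindent(R) \emph{Each $X_i$ takes finitely many values. For some $r>0$ and each
coordinate vector $e_l$, at least $2k$ of the $X_i$ are uniform on $\{-re_l,re_l\}$.}

\medskip\noindent Indeed, choose finite-valued Borel maps $q_N$ with $q_N(x)\to x$ for all
$x$. Apply $q_N$ to every $X_i$ and $Y_i$, and append to each family $2kd$ new independent
summands as in (R), with $r=1/N$. The resulting sums $S_N$ and $T_N$ converge almost surely
to $S$ and $T$. If $d_c(S_N,T_N)\le\beta$ for all $N$, then for $t>0$,
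\[
\P(T\in A)\le\liminf_N\P(g(T_N)\le t)\le\beta+\limsup_N\P(g(S_N)\le t)\le\beta+\P(g(S)\le t).
\]
Let $t\downarrow0$, and then exchange the roles of $S$ and $T$. From now on we assume (R).

The distance $d_c$ is invariant under invertible linear maps. Our choice of coordinates is a
version of Maronna's robust scatter matrix \cite{Ma}. For a positive definite matrix $M$,
write $|x|_M=|M^{-1/2}x|$.

\begin{lemma}\label{iso}
Let $\delta\ge k^{-1/2}$. After one invertible linear map is applied to all the summands,
\begin{equation}\label{isoeq}
\sum_i\E b_ib_i^t=I,\qquad\text{and in particular}\qquad\sum_i\E|b_i|^2=d.
\end{equation}
\end{lemma}

\begin{proof}
The map $F(M)=\sum_i\E[D_iD_i^t\min\{1,\delta^2/|D_i|_M^2\}]$ is continuous and monotone,
and $F(M)\preceq F_\infty:=\sum_i\E D_iD_i^t$. For small $t>0$, each special summand in (R)
contributes $\frac12\delta^2te_le_l^t$ to $F(tI)$. Hence
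$F(tI)\succeq k\delta^2tI\succeq tI$. So $F$ maps the compact convex set
$\{tI\preceq M\preceq F_\infty\}$ into itself, and it has a fixed point $M$ by Brouwer's
theorem. Apply $M^{-1/2}$.
\end{proof}

The next two lemmas contain our only use of $k$-wise independence. The first is related to
the estimate for products of bounded variables of Gopalan, Kane and Meka \cite{GKM}. Given
sets $B_i\subset\R^d$, call $\{(i,x_i):x_i\in B_i\}$ the \emph{record} of
$x=(x_1,\dots,x_n)$.

\begin{lemma}\label{prod}
Let $k\ge4$. Suppose that $\sum_i\P(X_i\in B_i)\le v$, and that the real functions $f_i$
satisfy $\sum_i\Var f_i(X_i)\le v$. If $\Phi$ is a function of the record with $|\Phi|\le1$,
then
\[
\Big|\E\,\Phi(X)e^{\mathrm i\sum_if_i(X_i)}-\E\,\Phi(Y)e^{\mathrm i\sum_if_i(Y_i)}\Big|
\le Ce^{Cv-k}.
\]
\end{lemma}

\begin{proof}
We may assume that $\E f_i(X_i)=0$. Enlarge $B_i$ by $\{|f_i|>1\}$, so that now
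$\sum_i\P(X_i\in B_i)\le2v$. Absorb into $\Phi$ the terms $f_i(x_i)$ with $x_i\in B_i$, and
centre the remaining terms. The function under study becomes $\Phi e^{\mathrm iw}$, where
$w(X)$ is a sum of independent centred terms, bounded by $2$, of total variance at most $v$.

Let $H(x)=\{i:x_i\in B_i\}$, and let $N$ be its cardinality. Extend $\Phi$ by zero to
records that do not occur. M\"obius inversion gives
$\Phi(x)=\sum_{H\subset H(x)}\phi_H(x_H)$ with $|\phi_H|\le2^{|H|}$. Choose an even integer
$\ell\in[k/4,k/2]$, and let $\Phi_\ell$ be the part of this sum with $|H|<\ell$. If
$N<\ell$, then $\Phi_\ell=\Phi$. Otherwise $\binom Nj\le\binom N\ell\binom\ell j$ for
$j<\ell$. In both cases $|\Phi-\Phi_\ell|\le3^\ell\binom N\ell$. Let $P_\ell$ be the Taylor
polynomial of $e^{\mathrm iw}$ of degree $\ell-1$. Then
\[
|\Phi e^{\mathrm iw}-\Phi_\ell P_\ell|\le
R:=\frac{w^\ell}{\ell!}+3^\ell\binom N\ell\Big(1+\frac{w^\ell}{\ell!}\Big).
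\]
Both $\Phi_\ell P_\ell$ and $R$ are sums of functions of at most $2\ell\le k$ coordinates.
They therefore have the same expectations under $X$ and $Y$, and the required difference is
at most $2\E R(X)$.

With $a=e^4$, we have $R\le3a^{-\ell}(1+3a)^N\cosh(aw)$ and $a^{-\ell}\le e^{-k}$. By the
independence of the $X_i$, both $\E(1+3a)^{2N}$ and $\E\cosh(2aw)$ are at most $e^{Cv}$. The
Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{lemma}\label{tv}
There is an absolute constant $c_0\in(0,1/8]$ with the following property. Suppose that
$k\ge4$, $d\log k\le c_0k$, and
\begin{equation}\label{tvhyp}
\sum_i\E\min\{1,|D_i|^2/\delta^2\}\le c_0k,\qquad
\sum_i\E[D_iD_i^t\one\{|D_i|\le\delta\}]\preceq I .
\end{equation}
Let $\nu$ be independent of $X$ and $Y$, with $\E|\nu|^2\le d$, and suppose that its
characteristic function satisfies $\int_{|t|^2>c_0k}|\hat\nu(t)|\,dt\le k^{-2d}$. Then
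$\dtv(S+\nu,T+\nu)\le C/k$.
\end{lemma}

\begin{proof}
By averaging over $X_i'$, choose points $a_i$ such that
\[
p_i:=\P(|X_i-a_i|>\delta/2)\le\P(|D_i|>\delta/2)\le4\E\min\{1,|D_i|^2/\delta^2\}.
\]
If $p_i\le1/2$, put $B_i=\{x:|x-a_i|>\delta/2\}$ and $m_i=\E[X_i\mid X_i\notin B_i]$.
Otherwise put $B_i=\R^d$ and $m_i=0$. Then $\sum_i\P(X_i\in B_i)\le8c_0k$. Write
\[
\sum_ix_i=h(x)+w(x),\qquad w(x)=\sum_i(x_i-m_i)\one\{x_i\notin B_i\},
\]
so that $h$ is a function of the record. The terms of $w(X)$ are centred. The $i$th term is
zero if $p_i>1/2$, and otherwise it has covariance
\[
\frac{\E[D_iD_i^t\one\{X_i,X_i'\notin B_i\}]}{2(1-p_i)}\preceq
\E[D_iD_i^t\one\{|D_i|\le\delta\}].
\]
Hence $\Cov w(Y)=\Cov w(X)\preceq I$. Under both $X$ and $Y$, the vector $w+\nu$ lies outside
$Q=[-k,k]^d$ with probability at most $2d/k^2\le2/k$.

For a Borel set $E$, Fourier inversion gives
\[
\P(S+\nu\in E,\ w(X)+\nu\in Q)=\frac1{(2\pi)^d}\int_Q\int_{\R^d}\hat\nu(t)
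e^{-\mathrm i\ip{t,y}}\,\E\big[\one_E(h(X)+y)e^{\mathrm i\ip{t,w(X)}}\big]\,dt\,dy,
\]
and the same formula holds for $T$ and $Y$. When $|t|^2\le c_0k$, Lemma \ref{prod} applies
with $v=8c_0k$. If $c_0$ is small enough, the two inner expectations then differ by at most
$Ce^{-k/2}$. The two probabilities thus differ by at most
\[
k^d\big\{C(2\sqrt k)^de^{-k/2}+2k^{-2d}\big\}\le C/k,
\]
where we used $k^{2d}\le e^{k/4}$.
\end{proof}

The following estimate is needed for \eqref{first}. Its proof, like that of Lemma \ref{lo},
uses the monotonicity of the gradient of a convex function, as in the concentration
inequality approach of Chen and Fang \cite{CF}. Exchangeable pairs with truncated
increments also appear in \cite{Li}.

\begin{lemma}\label{curv}
Assume \eqref{isoeq}. If $\psi$ is convex and $1$-Lipschitz and $u\ge\delta$, then
\begin{equation}\label{curveq}
\E[\psi_u(S)-\psi(S)]\le9\sqrt d\,u^2.
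\end{equation}
Consequently, $\P(|g(S)|\le3u)\le C\sqrt d\,u$.
\end{lemma}

\begin{proof}
Replacing $\psi$ by $\psi_r$ and letting $r\downarrow0$, we may assume that $\psi$ is smooth
with bounded second derivatives. Put $F=\psi_u$. Exchanging $X_i$ and $X_i'$ turns $(S,b_i)$
into $(S-D_i,-b_i)$. The $b_i$ are independent and symmetric, so
\begin{equation}\label{pair}
\sum_i\E\ip{b_i,\nabla F(S)-\nabla F(S-D_i)}=2\E\Big\langle\sum_ib_i,\nabla F(S)\Big\rangle
\le2\sqrt d.
\end{equation}
Since $F$ is convex and $b_i$ is a shortening of $D_i$, the $i$th inner product on the left
is at least
\[
\ip{b_i,\nabla F(S)-\nabla F(S-b_i)}=\int_0^1\partial_{b_i}^2F(S-tb_i)\,dt.
\]
Let $|b|\le\delta$ and $0\le t\le1$. Shifting the Gaussian density, and using
$\partial_b^2\psi\ge0$ and $e^{-y}\ge1-y$, we obtain
\begin{align*}
\sqrt e\,\partial_b^2F(x-tb)&\ge e^{t^2|b|^2/(2u^2)}\partial_b^2F(x-tb)
=\E\big[\partial_b^2\psi(x+uZ)e^{-t\ip{b,Z}/u}\big]\\
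&\ge\partial_b^2F(x)-t\,\partial_b^3F(x).
\end{align*}
With \eqref{pair}, this gives
\[
\E\Big\langle\sum_ib_i^{\otimes2},\nabla^2F(S)\Big\rangle\le2\sqrt{ed}
+\frac12\E\Big\langle\sum_ib_i^{\otimes3},\nabla^3F(S)\Big\rangle .
\]
By independence and symmetry, $\E\|\sum_ib_i^{\otimes2}-I\|^2\le d\delta^2$ and
$\E\|\sum_ib_i^{\otimes3}\|^2\le d\delta^4$. It follows from \eqref{hs} that
\[
\E\,\Delta\psi_u(S)\le\sqrt d\Big(2\sqrt e+\frac{\delta^2}{\sqrt2\,u^2}+\frac\delta u\Big)
\le6\sqrt d\qquad(u\ge\delta).
\]
By \eqref{conv} and the heat equation,
$\psi_u-\psi\le\psi_{2u}-\psi_u=\int_u^{2u}r\Delta\psi_r\,dr$. This proves \eqref{curveq}.

For the last assertion, take $\psi=(g-3u)_+$. If $|g(x)|\le3u$, then $\psi(x)=0$, while a
unit subgradient of $g$ at $x$ shows that $\psi_u(x)\ge u\,\E(Z_1-6)_+$. Now apply
\eqref{curveq} and Markov's inequality.
\end{proof}

The remaining three lemmas are needed for \eqref{second}. The first shows that for a very
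thin shell the factor $\sqrt d$ in Lemma \ref{curv} can be replaced by a logarithmic one.
Related Littlewood--Offord inequalities were proved for polytopes in \cite{OST}, and for
sets in convex position in fixed dimension in \cite{FKS,GK}. The use of leverage scores in
its proof is familiar from $\ell_1$ row sampling \cite{CP}. We shall use the identity in law
\begin{equation}\label{sym}
S\overset{d}{=}\frac12\sum_i(X_i+X_i')+\frac12\sum_i\xi_iD_i,
\end{equation}
where the $\xi_i$ are independent uniform signs, independent of $(X,X')$.

\begin{lemma}\label{lo}
Assume \eqref{isoeq} with $\delta\le1/2$, and put $\eta=\delta^2/d$. Then
\[
\P(|g(S)|\le\eta)\le C\delta\sqrt{\log(d/\delta^2)}+2de^{-c/\delta^2}.
\]
\end{lemma}

\begin{proof}
Represent $S$ by \eqref{sym} and condition on $(X,X')$. By Lemma \ref{bern}, we may assume
that $Q=\sum_ib_ib_i^t\succeq I/2$, at the cost of the last term. Define
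\[
\rho(t)=\min\{|t|,t^2/\eta\},\qquad
\mathcal U=\Big\{u\in\R^d:\sum_i\rho(\ip{u,b_i})=1\Big\}.
\]
The set $\mathcal U$ is compact and meets every ray from the origin. It lies in the unit
ball, because $|u|>1$ implies
$\sum_i\rho(\ip{u,b_i})\ge u^tQu/(\delta|u|)\ge|u|/(2\delta)>1$.

Put $B=\sum_i\xi_ib_i$ and $\beta_i=\ip{Q^{-1}b_i,B}$, so that $B=\sum_i\beta_ib_i$. Each
$\beta_i$ is a Rademacher sum of variance $b_i^tQ^{-1}b_i\le2\delta^2$, and these variances
add up to $d$. Khintchine's inequality with $p=2\log(d/\delta^2)$ gives
\[
\E\max_i|\beta_i|\le\Big(\sum_i\E|\beta_i|^p\Big)^{1/p}
\le\sqrt p\,\big(d(2\delta^2)^{p/2-1}\big)^{1/p}\le C\delta\sqrt p .
\]
For $u\in\mathcal U$, split $\ip{u,B}=\sum_i\beta_i\ip{u,b_i}$ according to whether
$|\ip{u,b_i}|>\eta$. This shows that
$|\ip{u,B}|\le\max_i|\beta_i|+(\eta\sum_i\beta_i^2)^{1/2}$. Since $\eta d=\delta^2$,
\begin{equation}\label{supB}
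\E\sup_{u\in\mathcal U}|\ip{u,B}|\le C\delta\sqrt{\log(d/\delta^2)}.
\end{equation}

Let $\tilde g(x)=\max_{u\in\mathcal U}\min_{a\in A}\ip{u,x-a}$, and let $u(x)$ be a
maximizer. The function $\tilde g$ is convex and $1$-Lipschitz, and it vanishes on
$\partial A$. Hence $|\tilde g|\le|g|$. Put $\Lambda(t)=\eta\log(1+e^{t/\eta})$. Then
$\psi=\Lambda\circ\tilde g$ is convex, and $\gamma(x)=\Lambda'(\tilde g(x))u(x)$ is a
subgradient of $\psi$ at $x$. For all $x$ and $v$, with $t=\ip{u(x),v}$,
\begin{align*}
\ip{\gamma(x+v)-\gamma(x),v}&\ge\psi(x+v)-\psi(x)-\ip{\gamma(x),v}\\
&\ge\Lambda(\tilde g(x)+t)-\Lambda(\tilde g(x))-\Lambda'(\tilde g(x))t
\ \ge\ c\rho(t)\one\{|\tilde g(x)|\le\eta\}.
\end{align*}
The last step holds because $\Lambda$ is convex and $\Lambda''\ge c/\eta$ on
$[-2\eta,2\eta]$.

Take $x=S$ and $v=-\xi_iD_i$, so that $S^i=S+v$ is the result of flipping $\xi_i$. Multiply
by $\lambda=\min\{1,\delta/|D_i|\}$ and use $\lambda\rho(t)\ge\rho(\lambda t)$. This gives
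\[
\ip{\gamma(S)-\gamma(S^i),\xi_ib_i}\ge c\rho(\ip{u(S),b_i})\one\{|\tilde g(S)|\le\eta\}.
\]
Sum over $i$ and take expectations. The left side becomes $2\E\ip{\gamma(S),B}$, and the
right side becomes $c\,\P(|\tilde g(S)|\le\eta)$. As $0\le\Lambda'\le1$, the lemma follows
from \eqref{supB}.
\end{proof}

We next compare a smoothed Rademacher sum with a Gaussian vector. Inequalities of
Brascamp--Lieb type were used for Berry--Esseen bounds, in a different setting, by Klartag
and Sodin \cite{KS}.

\begin{lemma}\label{clt}
Let $W=\sum_i\xi_ia_i+G$, where the $a_i$ are fixed vectors with $|a_i|\le\delta$ and $G$ is
an independent centred Gaussian vector. Suppose that $\Cov W=I$ and
$\Cov G\succeq\sigma^2I$, where $0<\sigma^2\le1/2$. Then
\[
\dtv(W,Z)\le C\sqrt d\,\big(\delta^2+\sigma^{-1}e^{-c\sigma^2/\delta^2}\big).
\]
\end{lemma}

\begin{proof}
The law of $W$ is a finite mixture of nondegenerate Gaussian laws with covariance at most
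$I$. Its density $r$ relative to the law of $Z$ is therefore square integrable. Let
$H_\alpha$ be the Hermite polynomials, and put $q(z)=e^{-z^2/2}\cosh z$. For
$z\in\mathbb C^d$, with the bilinear inner product,
\[
\sum_\alpha\frac{z^\alpha}{\alpha!}\E H_\alpha(W)=\E e^{\ip{z,W}-\ip{z,z}/2}
=\prod_iq(\ip{a_i,z}).
\]
Let $\omega$ have independent coordinates with density $\pi^{-1}e^{-|\omega_j|^2}$ on
$\mathbb C$. The monomials $\omega^\alpha$ are orthogonal, and
$\E|\omega^\alpha|^2=\alpha!$. Hence
\[
\E\,r(Z)^2=\sum_\alpha\frac{(\E H_\alpha(W))^2}{\alpha!}=\E\prod_i|q(\ip{a_i,\omega})|^2.
\]
Discard the zero vectors, and write $a_i=\sqrt{(1-\sigma^2)p_i}\,u_i$ with $|u_i|=1$. Then
$\sum_ip_iu_iu_i^t\preceq I$, $\sum_ip_i\le d$ and $p_i\le2\delta^2$. Lemma \ref{bl},
applied in $\mathbb C^d=\R^{2d}$ to the projections onto the planes $\mathbb Cu_i$, gives
\[
\E\,r(Z)^2\le\prod_iJ(p_i)^{p_i},\qquad
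J(p)=\E|q(z)|^{2/p},\quad z=\sqrt{(1-\sigma^2)p}\;\omega_1 .
\]

Since $|\cosh z|\le e^{(\operatorname{Re}z)^2/2}$, we have $|q(z)|^2\le e^{|z|^2}$. The
event $|z|>1/2$ therefore contributes to $J(p)$ at most
$\int_{1/(4p)}^\infty e^{-\sigma^2t}dt=\sigma^{-2}e^{-\sigma^2/(4p)}$.

On the disc $|z|\le1/2$, the function $\log q$ is analytic and $|\log q(z)|\le|z|^4$. There
$y=(2/p)\operatorname{Re}\log q(z)$ satisfies $|y|\le2p|\omega_1|^4$ and
$|y|\le|\omega_1|^2/2$. By the mean value property, $\E[y\one\{|z|\le1/2\}]=0$. Using
$e^y\le1+y+y^2e^{|y|}$, we find that the disc contributes at most $1+Cp^2$. Altogether,
\[
\E\,r(Z)^2\le\exp\big\{d\big(C\delta^4+\sigma^{-2}e^{-\sigma^2/(8\delta^2)}\big)\big\}.
\]
If the exponent exceeds $1$, the lemma is trivial. Otherwise it follows from
$\dtv(W,Z)^2\le\E\,r(Z)^2-1$.
\end{proof}

\begin{lemma}\label{smooth}
Suppose that the law of $V$ is a mixture of Gaussian laws with covariances at least $I/8$,
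and that $\dtv(U+sZ,V)\le\tau$ for some $s>0$. Then, for every $\lambda\ge1$,
\[
d_c(U,V)\le C\log(2d)\,\big(\tau+\sqrt d\,s^2+d^{1/4}\lambda s+e^{-\lambda^2/2}\big).
\]
\end{lemma}

\begin{proof}
Let $\beta$ be the expression in the last brackets, and put $F(t)=\P(g(V)\le t)$. The law of
$V$ is a convolution with $N(0,I/8)$. Lemma \ref{ball} therefore gives
$F(t+r)-F(t)\le Cd^{1/4}r$. Pinsker's inequality for two Gaussian laws gives
$\dtv(V+\sqrt3\,sZ,V)\le C\sqrt d\,s^2$, and so $\dtv(U+2sZ,V)\le\tau+C\sqrt d\,s^2$. By
Gaussian concentration, $\P(|g(x+uZ)-g_u(x)|>\lambda u)\le2e^{-\lambda^2/2}$ for every $x$.
Combining these facts, we get
\begin{equation}\label{cdf}
|\P(g_u(U)\le t)-F(t)|\le C\beta\qquad(u\in\{s,2s\},\ t\in\R).
\end{equation}
Since $g\le g_s$, it follows that $\P(U\in A)\ge F(0)-C\beta$.

For the upper bound, note that \eqref{cdf} and $g_s\le g_{2s}$ imply
\[
\P\big(g_s(U)\le t<g_{2s}(U)\big)\le C\beta\qquad(t\in\R).
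\]
Suppose that $x\in A$ and $g_s(x)>s$. Then $g_s(x)\le s\sqrt d$, and $g_{2s}(x)\ge2g_s(x)$
by \eqref{conv}. Hence $g_s(x)\le2^js<g_{2s}(x)$ for some integer $j$ with
$1\le j\le\lceil\log_2\sqrt d\rceil$. Therefore
\[
\P(U\in A)\le\P(g_s(U)\le s)+C\beta\log(2d)\le F(0)+C\beta\log(2d).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\kappa=d_c(S,T)$. In proving either bound we may assume that its right-hand side,
without the constant $C$, is smaller than any prescribed absolute constant. In particular,
$k$ is large and $d\log k\le c_0k$.

\medskip\noindent\emph{Proof of \eqref{first}.}
Take $\delta^2=d/(c_0k)$ and use the coordinates of Lemma \ref{iso}. Then \eqref{tvhyp}
holds. Let $\zeta\in\R^d$ have independent coordinates with density proportional to
$(\sin(x/4)/x)^4$. These coordinates have finite variance, and their characteristic function
is supported in $[-1,1]$. Put $\nu=\delta O\zeta$, where $O$ is an independent uniformly
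distributed orthogonal matrix. Then $\hat\nu(t)=0$ for $|t|^2>d/\delta^2=c_0k$, and
$\E|\nu|^2\le Cd\delta^2\le d$. By Lemma \ref{tv},
\begin{equation}\label{tv1}
\dtv(S+\nu,T+\nu)\le C/k .
\end{equation}

Put $\theta=2\delta|\zeta|/\sqrt d$, so that $\E\theta^2\le C\delta^2$. Given $\theta$, the
vector $\nu$ is uniform on the sphere of radius $\theta\sqrt d/2$. The conditional mean of
$Z$ given its direction has length $\E|Z|\ge\sqrt d/2$. Thus, by Jensen's inequality, every
convex Lipschitz function $f$ satisfies
\begin{equation}\label{jensen}
f(x)\le\E[f(x+\nu)\mid\theta]\le f_\theta(x).
\end{equation}
If $f$ is $3$-Lipschitz, the Poincar\'e inequality on the sphere gives
$\Var(f(x+\nu)\mid\theta)\le C\theta^2$; this is trivial for $d=1$. By Chebyshev's
inequality,
\begin{equation}\label{cheb}
\P(\theta>u)+\P\big(|f(x+\nu)-\E[f(x+\nu)\mid\theta]|\ge u\big)\le C\delta^2/u^2 .
\end{equation}

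Fix $A$ and a number $s\ge\delta$. The function $h=2g_s-g_{4s}$ is $3$-Lipschitz, and
$h\le2g_{2s}-g_{4s}\le g$ by \eqref{conv}. Define nested sets
\[
E^-=\{g<-s\}\subset E^+=\{h\le s\}.
\]
On seeing $x+\nu$, we guess that $x\in A$ if $x+\nu\in E^-$, and that $x\notin A$ if
$x+\nu\notin E^+$. Otherwise we make no guess. Let $e_1(x)$ be the probability of a wrong
guess, and let $e_2(x)$ be the probability of no guess. Then
$|\one_A(x)-\P(x+\nu\in E^-)|\le e_1(x)+e_2(x)$. Applying \eqref{tv1} to $E^-$ and to
$E^+\setminus E^-$, we get
\begin{equation}\label{guess}
|\P(S\in A)-\P(T\in A)|\le\E e_1(S)+\E e_1(T)+2\E e_2(S)+C/k.
\end{equation}

For $u\ge s$, put
\[
N_u=\{g\le u\}\setminus\{g_u\le-u\},\qquad
N_u'=\{|g|\le3u\}\cup\{g_{5u}-g>u\}.
\]
The following three estimates come from \eqref{cheb}, applied to $g$ and $h$, once the
conditional means given $\theta$ have been located by \eqref{jensen}.

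(a) \emph{For every $x$, $e_1(x)\le C\delta^2/s^2$.} If $x\notin A$, the conditional mean of
$g(x+\nu)$ is positive, while a wrong guess needs $g(x+\nu)<-s$. If $x\in A$ and
$\theta\le s$, the conditional mean of $h(x+\nu)$ is at most
$2g_{2s}(x)-g_{4s}(x)\le g(x)\le0$, while a wrong guess needs $h(x+\nu)>s$.

(b) \emph{For $x\notin N_u$, $e_1(x)\le C\delta^2/u^2$.} If $g(x)>u$, the conditional mean
of $g(x+\nu)$ exceeds $u$, while a wrong guess needs $g(x+\nu)<0$. If $g_u(x)\le-u$, then
$x\in A$, and for $\theta\le u$ that mean is at most $-u$. A wrong guess then needs
$g(x+\nu)\ge h(x+\nu)>0$.

(c) \emph{For $x\notin N_u'$, $e_2(x)\le C\delta^2/u^2$.} Suppose that $\theta\le u$. If
$g(x)<-3u$, the conditional mean of $g(x+\nu)$ is at most $g_{5u}(x)<-2u$. If $g(x)>3u$, the
conditional mean of $h(x+\nu)$ is at least $2g(x)-g_{5u}(x)>2u$. No guess is made only when
$g(x+\nu)\ge-u$ and $h(x+\nu)\le u$.

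Lemma \ref{curv} and Markov's inequality give $\P(S\in N_u')\le C\sqrt d\,u$. The set $N_u$
is contained in $N_u'$, and it is the difference of two nested convex sets. By the
definition of $\kappa$,
\[
\P(T\in N_u)\le\P(S\in N_u)+2\kappa\le C\sqrt d\,u+2\kappa .
\]
Every $x$ belongs to $N_{2^js}$ for some $j\ge0$. Considering the first such $j$, and
likewise for $N_u'$, we deduce from (a)--(c) that
\[
e_1\le\frac{C\delta^2}{s^2}\sum_{j\ge0}4^{-j}\one_{N_{2^js}},\qquad
e_2\le C\sum_{j\ge0}4^{-j}\one_{N'_{2^js}} .
\]
Substituting in \eqref{guess} and taking the supremum over $A$ yields the recursive
inequality
\[
\kappa\le C\sqrt d\,s+\frac{C\delta^2}{s^2}\,\kappa+\frac Ck .
\]
Choose $s$ to be a large absolute multiple of $\delta$, so that the coefficient of $\kappa$
on the right is at most $1/2$. Then $\kappa\le C\sqrt d\,\delta+C/k$, which is
\eqref{first}.

\medskip\noindent\emph{Proof of \eqref{second}.}
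Put
\[
L=\log k,\qquad\delta^2=\frac{6dL}{c_0k},\qquad s^2=KL\delta^2,
\]
where $K\ge4$ is an absolute constant to be chosen below. By the smallness assumption, we
have $\delta\le s\le d^{-1/4}/2$ and $de^{-c/\delta^2}\le1/k$. We start in the coordinates of
Lemma \ref{iso}.

First we add a very small Gaussian vector. Let $G$ be an independent $N(0,\alpha I)$ vector
with $\alpha=k^{-4}$, and put $\kappa'=d_c(S+G,T+G)$. Since $\eta=\delta^2/d\ge1/k$, we have
$\P(|G|>\eta/2)\le4/k$. Thus
\[
\P(T\in A)\le\P\big(g(T+G)\le\eta/2\big)+4/k\le\P(g(S)\le\eta)+\kappa'+8/k .
\]
In the same way, $\P(T\in A)\ge\P(g(S)\le-\eta)-\kappa'-8/k$. By Lemma \ref{lo},
\begin{equation}\label{kk}
\kappa\le\kappa'+C\delta\sqrt L .
\end{equation}

Next we change coordinates again, so that $G$ and the small increments alone supply the
whole covariance. For positive definite $M$, let
\[
\Psi(M)=\log\det M+\alpha\tr M^{-1}+\sum_i\E\min\{|D_i|_M^2,\delta^2\}.
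\]
This function is continuous, and it tends to infinity when an eigenvalue of $M$ tends to $0$
or $\infty$. Let $M$ be a minimizer, and put
$Q=\alpha I+\sum_i\E[D_iD_i^t\one\{|D_i|_M\le\delta\}]$. For every positive definite $M_1$,
\[
\Psi(M_1)\le\log\det M_1+\tr(M_1^{-1}Q)+\delta^2\sum_i\P(|D_i|_M>\delta),
\]
with equality at $M_1=M$. So $M$ also minimizes the right-hand side, whose only minimizer is
$Q$. Hence $M=Q\succeq\alpha I$. By \eqref{isoeq}, $\Psi(I)=\alpha d+d\le2d$, and therefore
\[
\sum_i\E\min\{|D_i|_M^2,\delta^2\}\le\Psi(I)-\log\det M\le2d+4dL\le6dL .
\]
Apply $M^{-1/2}$ to all the summands and to $G$, keeping the same notation. This does not
change $\kappa'$. In the new coordinates \eqref{tvhyp} holds, and
\begin{equation}\label{full}
\Cov G+\sum_i\E[D_iD_i^t\one\{|D_i|\le\delta\}]=I .
\end{equation}
Lemma \ref{tv} applies with $\nu=sZ$, because
\[
\int_{|t|^2>c_0k}e^{-s^2|t|^2/2}\,dt\le e^{-s^2c_0k/4}(4\pi/s^2)^{d/2}
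\le e^{-3KdL^2/2}(4\pi k)^{d/2}\le k^{-2d}.
\]
Adding the independent vector $G$, we obtain
\begin{equation}\label{tv2}
\dtv(S+G+sZ,\ T+G+sZ)\le C/k .
\end{equation}

Now represent $S$ by \eqref{sym}. Condition on $(X,X')$ and on the signs $\xi_i$ with
$|D_i|>\delta$. The conditional covariance of $S+G+sZ$ is
\[
\Gamma=\frac14\sum_iD_iD_i^t\one\{|D_i|\le\delta\}+\Cov G+s^2I .
\]
By \eqref{full} and Lemma \ref{bern}, we have $I/8\preceq\Gamma\preceq2I$ with probability
at least $1-2/k$. On this event, centre the vector and multiply it by $\Gamma^{-1/2}$. The
result satisfies the hypotheses of Lemma \ref{clt}, with $2\delta$ in place of $\delta$ and
with $\sigma^2=s^2/2$. Its total variation distance from $Z$ is thus at most
\[
C\sqrt d\,\big(\delta^2+\sqrt k\,e^{-cKL}\big)\le C\sqrt d\,\delta^2,
\]
provided that $K$ is large enough. Averaging over the conditioning, we find a random vector
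$V$, whose law is a mixture of Gaussian laws with covariances at least $I/8$, such that
$\dtv(S+G+sZ,V)\le C\sqrt d\,\delta^2$. Here we used $1/k\le\delta^2$. By \eqref{tv2}, the
same bound holds for $T+G+sZ$.

Finally, apply Lemma \ref{smooth} with $\lambda=\sqrt{2L}$ to $U=S+G$ and to $U=T+G$. Since
$d^{1/4}s\le1$,
\[
\kappa'\le C\log(2d)\big(\sqrt d\,s^2+d^{1/4}s\sqrt L+1/k\big)
\le\frac{Cd^{3/4}\log(2d)L^{3/2}}{\sqrt k}.
\]
Together with \eqref{kk}, this proves \eqref{second}.
\end{proof}

\end{document}
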